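# Anderson localization on the uniform infinite planar triangulation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, outside a deterministic bounded interval, the Laplacian and the adjacency operator of the uniform infinite planar triangulation almost surely have dense pure point spectrum with exponentially decaying eigenfunctions. No random potential is added: the only disorder is the geometry.

## 0. Introduction and main results

This paper is about point spectrum that is produced by negative curvature. Donnelly and Li [DL] showed that a complete, simply connected, negatively curved manifold has discrete spectrum if its curvature tends to $-\infty$. Fujiwara [Fu] treated the normalized Laplacian of rapidly branching trees. Write $A$ for the adjacency operator of a graph, $D$ for multiplication by the degree, and $\Delta=D-A$. The analogue for tessellations is due to Keller [Ke].

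**Theorem (Keller).** *A planar tessellation has $\sigma_{\rm ess}(\Delta)=\emptyset$ if and only if its curvature tends to $-\infty$ at infinity. In this case $\Delta$ has pure point spectrum.*

In a triangulation the curvature at $v$ is $1-\deg(v)/6$. A statistically homogeneous triangulation never satisfies Keller's hypothesis. Its curvature may be unbounded below, but each configuration of large degrees then recurs infinitely often, and waves might travel from one copy to the next. We show that at high energy they do not, for the canonical random triangulation.

The *uniform infinite planar triangulation* (UIPT) of Angel and Schramm [AS] is the local limit of uniformly random rooted triangulations of the sphere. We take the version without loops and multiple edges, which is a tessellation in the sense of [Ke]. Its root vertex is denoted by $o$.

**Theorem 1.** *There is a constant $E_0<\infty$ such that the following holds almost surely for the UIPT.*

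*(i) $\Delta$ and $A$ are essentially self-adjoint on the finitely supported functions, with $\sigma(\Delta)=[0,\infty)$ and $\sigma(A)=\mathbb R$.*

*(ii) Both operators have pure point spectrum in $\{|E|\ge E_0\}$. The corresponding spectral subspaces have orthonormal bases of eigenfunctions satisfying*
$$|u(x)|\le C_u\,2^{-d(o,x)/10}.$$

Volume growth [An] and recurrence [GN] of the UIPT are well understood. Bordenave, Sen and Virág [BSV, Question 1.11] asked about its spectral measure. To our knowledge, its almost sure spectral type was not known on any interval. Theorem 1 leaves the energies $|E|<E_0$ open, and it makes no claim about the normalized Laplacian.

Localization caused by vertices of large degree was proved for Erdős–Rényi graphs of growing mean degree in [ADK]. On random triangulations it has been observed numerically [PCSV]. For a random potential on $\mathbb Z^2$ with uniform law, the preprint [OA] obtains pure point spectrum at all energies.

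Geometric disorder is discrete, so our problem is closer to the Anderson–Bernoulli model. There, localization near the spectral edge was proved in [BK] in the continuum and in [DS, LZ, LLZ] on $\mathbb Z^d$; see also [Im, LSZ]. The UIPT has three further difficulties.

- Distant regions are not independent.
- There is no uniform bound on degrees or on volume growth.
- $\Delta$ has finitely supported eigenfunctions at arbitrarily high energy (Section 5). So unique continuation and the Wegner estimate both fail.

We split the proof into an analytic part and a geometric part. The terms are defined in Section 1. A *random filling* inserts octahedra at random into the faces of a fixed triangulation. A graph is *tame* if its volume growth is polynomial away from sets that are sparse on every scale.

**Theorem 2.** *For $\nu\in\mathbb N$ and $\theta>0$ there is $\lambda_0$ with the following property. Let $T$ be a triangulation whose complete filling is $(\nu,\lambda)$-tame, where $\lambda\ge\lambda_0$. Then every $\theta$-random filling of $T$ almost surely satisfies (ii), with $E_0=10^4\lambda^\nu$.*

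**Theorem 3.** *There are $\theta>0$ and a random triangulation $T$ such that, given $T$, the UIPT is a $\theta$-random filling of $T$. For every sufficiently large even $\lambda$, the complete filling of $T$ is almost surely $(16,\lambda)$-tame.*

Theorem 2 is proved by a multiscale analysis in the tradition of [FS]. The use of free sites and the way of eliminating the energy follow Bourgain and Kenig [BK]. The idea of removing resonances one at a time, with one influential site per annulus, is due to Imbrie [Im].

We replace unique continuation by the following estimate, which involves no geometry. It is a quantitative form of the Kalman–Hautus criterion of control theory. It uses integrality in the same way as Lück's approximation theorem [Lü].

**Proposition 1.** *Let $H$ be a symmetric integer matrix with at most $N$ rows, $N\ge3$, and let $F$ be an integer matrix with the same number of rows. Suppose $\|H\|\le2N$ and $\|F\|\le N$. Let $\mathcal K$ be the smallest $H$-invariant subspace containing the range of $F$. Then for all $v\in\mathcal K$ and $E\in\mathbb R$*
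$$\|v\|\le e^{N^3}\big(\|(H-E)v\|+\|F^{\mathsf T}v\|\big).$$

Section 1 contains the definitions and the proof of Proposition 1. Section 2 treats a fixed energy, and Section 3 proves Theorem 2. Theorem 3 is proved in Section 4. In Section 5 a class of examples determines the spectrum as a set and completes the proof of Theorem 1.

## 1. Random fillings and unique continuation

Let $T$ be a locally finite triangulation of the plane without loops or multiple edges, with root vertex $o$. To *fill* a face means to insert three mutually adjacent *inner vertices*, each joined to a different pair of corners. The six vertices then form an octahedron.

The *complete filling* $X$ is obtained by filling every face of $T$. In Sections 1–3, the distance $d$, the balls $B(x,r)$ and all paths refer to $X$.

Suppose the faces of $T$ are partitioned into finite *blocks*. For a block $b$, let $\bar b$ be the set of corners and inner vertices of its faces. We assume $\operatorname{diam}\bar b\le4$, and we say that $b$ meets a set if $\bar b$ does. Let the *states* $\omega_b\subseteq b$ be independent random subsets with the following property.

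**(R)** For each $f\in b$ there is $s\subseteq b\setminus\{f\}$ such that $\omega_b$ takes each of the values $s$ and $s\cup\{f\}$ with probability at least $\theta$.

Filling the faces in $\bigcup_b\omega_b$ gives a *$\theta$-random filling* $G_\omega$. Its graph distance is the restriction of $d$. We regard $G_\omega$ as a spanning subgraph of $X$ in which the unused inner vertices are isolated. This affects only the eigenvalue $0$.

We study
$$H=H_\omega=\eta D-A,\qquad \eta\in\{0,1\},$$
which covers both $\Delta$ and $-A$. The state of $b$ affects only the rows of $H$ indexed by $\bar b$. A real function $u$ is a *solution on $\Omega$* at energy $E$ if $(H-E)u=0$ on $\Omega$.

For $\nu\in\mathbb N$ and an even integer $\lambda$ put
$$\alpha=16(\nu+3)^2,\qquad q=3\nu\alpha^3,\qquad L_{-1}=\lambda,\qquad L_{k+1}=L_k^\alpha .$$
We call $X$ *$(\nu,\lambda)$-tame* if there are vertex sets $R_k$, $k\ge0$, with the following properties.

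- **(T1)** If $x\notin R_k$, $r\ge L_{k-1}$ and $d(x,y)+r\le3L_k$, then $|B(y,r)|\le r^\nu$.
- **(T2)** If $x\notin R_{k+1}$, then $|R_k\cap B(x,2L_{k+1})|\le L_k^\nu$.
- **(T3)** $R_k\cap B(o,L_{k+3})=\emptyset$ for all large $k$.

**Lemma 1.** *If $X$ is tame, then $|B(o,r)|\le r^\nu$ for large $r$, and $H$ is essentially self-adjoint on the finitely supported functions.*

**Proof.** The volume bound follows from (T1) and (T3). For large $k$ they also give $\deg x\le L_k^\nu\le\sqrt{d(o,x)}$ whenever $L_{k+2}\le d(o,x)\le L_{k+3}$.

Let $u\in\ell^2$ satisfy $Hu=\pm iu$, and put $s_r=\sum_{d(o,x)=r}|u(x)|^2$. Green's formula gives $s_0+\dots+s_r\le\sqrt{r+1}\,(s_r+s_{r+1})$ for large $r$. Since $\sum s_r<\infty$, this forces $u=0$. $\square$

**Proof of Proposition 1.** We may assume $\mathcal K\ne0$. If $|E|>4N$, then $\|(H-E)v\|\ge\|v\|$, so let $|E|\le4N$.

Let $O$ be the integer matrix obtained by stacking $F^{\mathsf T}H^j$ for $0\le j<N$. Its kernel is $\mathcal K^\perp$, and $\|O\|\le(4N)^N$. The product of the nonzero eigenvalues of $O^{\mathsf T}O$ is a positive integer. Hence
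$$\|Ov\|\ge(4N)^{-N(N-1)}\|v\|\qquad(v\in\mathcal K).$$
With $w=(H-E)v$ we have $H^jv=E^jv+\sum_{i<j}E^iH^{j-1-i}w$. Therefore $\|Ov\|\le\sqrt N(4N)^N(\|w\|+\|F^{\mathsf T}v\|)$. Finally, $\sqrt N(4N)^{N^2}\le e^{N^3}$. $\square$

A solution on all of $X$ is called *reduced* if it is orthogonal to every finitely supported eigenfunction. For eigenfunctions with a different eigenvalue this is automatic. Finitely supported eigenfunctions have algebraic eigenvalues, so every solution at a transcendental energy is reduced.

**Lemma 2.** *Let $\Omega$ be finite, let $\bar\Omega$ be the union of $\Omega$ and its neighbours, and let $N\ge\max(3,|\bar\Omega|)$.*

*(a) Let $u$ be a solution on $\Omega$ at a transcendental energy. If $|u|\le1$ at both ends of every edge leaving $\Omega$, then $|u|\le2N^2e^{N^3}$ on $\Omega$.*

*(b) Let $u$ be a reduced solution at energy $E$, and let $|E-E'|\le e^{-2N^3}$. Then there is a solution $u'$ on $\Omega$ at energy $E'$ with $\max_{\bar\Omega}|u-u'|\le\frac15\max_{\bar\Omega}|u|$.*

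**Proof.** Write $u=(v,g)$, where $v=u|_\Omega$ and $g=u|_{\bar\Omega\setminus\Omega}$. The equation reads $(H_\Omega-E)v=Fg$. Here $H_\Omega$ is the Dirichlet restriction and $F$ is the $0$–$1$ matrix of the edges of $G_\omega$ leaving $\Omega$. Proposition 1 applies to $H_\Omega$ and $F$.

(a) The matrix $H_\Omega-E$ is invertible, so $v=(H_\Omega-E)^{-1}Fg\in\mathcal K$. Both $\|Fg\|$ and $\|F^{\mathsf T}v\|$ are at most $N^2$.

(b) The space $\mathcal K^\perp$ is spanned by eigenvectors of $H_\Omega$ that lie in $\ker F^{\mathsf T}$. These are finitely supported eigenfunctions of $H$, so $v\in\mathcal K$.

Consider the map $(w,g')\mapsto(H_\Omega-E')w-Fg'$ from $\mathcal K\oplus\mathbb R^{\bar\Omega\setminus\Omega}$ to $\mathcal K$. Proposition 1 bounds its adjoint from below, so it has a right inverse of norm at most $2e^{N^3}$. It sends $u$ to $(E-E')v$. Subtracting from $u$ the preimage of $(E-E')v$ given by the right inverse yields $u'$. $\square$

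## 2. Resonances at a fixed energy

Let $X$ be tame, let $M=\lambda^\nu$, and fix a transcendental $E$ with $|E|\ge10^4M$. We take $\lambda$ large, depending only on $\nu$ and $\theta$. A *hub* is a vertex whose degree in $X$ exceeds $M$.

Let $\rho(x)\in\mathbb N\cup\{\infty\}$ be the least $r\ge1$ such that every solution $u$ on $B(x,r-1)$ satisfies
$$|u(x)|\le\tfrac14\max_{B(x,r)}|u|.\tag{1}$$
The equation at $x$ shows that $\rho(x)=1$ if $|E|\ge5\deg x$. In particular $\rho=1$ off the hubs, for every $\omega$.

A *chain* is a sequence of distinct vertices with $d(x_i,x_{i+1})\le\rho(x_i)$. A block is *$k$-free* if it meets none of the balls $B(y,\min(\rho(y),\sqrt{L_k}))$ centred at hubs $y$. Put $\beta_0=1$ and $\beta_{k+1}=\beta_k(1-2/\sqrt{L_k})$, so that $\beta_k\ge\frac12$. A vertex $x$ is *$k$-good* if the following hold.

- **(G1)** $\rho\le\sqrt{L_k}$ on $B(x,L_k)$.
- **(G2)** Every path from $x$ to a vertex at distance $L_k/2$ meets a $k$-free block.
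- **(G3)** Every chain from $x$ that leaves $B(x,L_k)$ has at least $\beta_kL_k$ steps.

Whether $x$ is $k$-good depends only on the blocks meeting $B(x,2L_k)$. These events are therefore independent for vertices at mutual distance greater than $5L_k$.

**Proposition 2.** *If $x\notin R_k$, then $\mathbb P(x\text{ is not }k\text{-good})\le L_k^{-q}$.*

We prepare the induction step. Write $\ell=L_k$ and $L=L_{k+1}$. Fix $x\notin R_{k+1}$, and let $S$ be the set of vertices in $B(x,2L)$ that are not $k$-good.

The event $\{\rho(y)\le r\}$ depends only on the rows of $H$ indexed by $B(y,r-1)$. Hence changing the states of $k$-free blocks changes none of the numbers $\min(\rho(y),\sqrt\ell+1)$. So it changes neither the set of $k$-free blocks nor $S$.

Call two configurations equivalent if they differ only in $k$-free blocks meeting $B(x,2L)$. By the last paragraph this is an equivalence relation. Given the equivalence class, the states of these finitely many blocks are independent and have their original laws. We write $\mathbb P^*$ for this conditional law.

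**Lemma 3.** *If $|S|\le\ell^{\nu+1}$ and $y\in S\cap B(x,L)$, then*
$$\mathbb P^*\big(\rho(y)>\sqrt L\big)\le\ell^{\nu+1}(1-\theta)^\ell .$$

**Proof.** We may assume $|E|\le5(2L)^\nu$, since otherwise $\rho(y)=1$ by (T1).

*Step 1: counting decaying solutions.* Let $W=L^{1/4}$. One of the annuli $\{iW<d(y,\cdot)\le(i+1)W\}$ with $0\le i\le|S|$ misses $S$. For this $i$ put
$$S'=S\cap B(y,iW),\qquad h=d(\cdot,S').$$
Then $\{h\le W\}\subseteq B(y,\sqrt L)$, and every vertex with $0<h\le W$ is $k$-good. Define
$$Y_0=S',\qquad Y_j=\{(j-1)\ell<h\le j\ell\},\qquad a_j(u)=\max_{Y_j}|u|.$$
All layers used below lie in $\{h\le W\}$.

Let $\mathcal S_j$ be the space of functions on $\{h\le(j+1)\ell\}$ that are solutions on $\{h<(j+1)\ell\}$. By (1), every $u\in\mathcal S_j$ satisfies
$$a_i\le\tfrac14\max(a_{i-1},a_{i+1}),\qquad1\le i\le j.\tag{2}$$
We say that $u$ *falls at $j$* if $a_{j+1}(u)<a_j(u)$. In this case (2) gives $0<a_i\le a_{i-1}/4$ for $1\le i\le j$. In particular $u$ falls at all smaller indices.

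Let $n_j$ be the largest dimension of a subspace of $\mathcal S_j$ whose nonzero elements all fall at $j$. Restriction to $S'$ is injective on such a subspace, so
$$|S'|\ge n_0\ge n_1\ge\cdots .$$

*Step 2: a cut made of free blocks.* Fix $j$ and put $j'=j+\ell$. Let $\Phi$ be the set of $k$-free blocks with $\bar b\subseteq Y_{j+2}\cup Y_{j+3}$, and let $\Lambda=\bigcup_{b\in\Phi}\bar b$. The set $\Lambda$ contains no hub. The space $\mathcal S_j$ and the numbers $n_0,\dots,n_j$ do not depend on the states in $\Phi$.

Every path from $S'$ to $Y_{j+4}$ contains a vertex with $h=(j+2)\ell$. By (G2) at that vertex, the path meets $\Lambda$. We claim that every $u\in\mathcal S_{j'}$ that falls at $j'$ satisfies
$$a_{j'+1}(u)<a_{j'}(u)\le4^{4-\ell}\max_\Lambda|u|.\tag{3}$$

Let $\mathcal O$ be the set of vertices $z$ such that every path from $S'$ to $z$ meets $\Lambda$. It contains $\Lambda$ and $Y_{j+4}$. If $z\in\mathcal O\setminus\Lambda$ and $h(z)\le j'\ell$, then $B(z,\rho(z))\subseteq\mathcal O$. This is clear when $\rho(z)=1$. For a hub it holds because the ball is connected and misses $\Lambda$.

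Consider the maximum of $|u|$ on $\mathcal O\cap\{h\le(j'+1)\ell\}$. It is not attained on $Y_{j'+1}$, because $a_{j'+1}<a_{j+4}$. By (1) it is then attained on $\Lambda$. So $a_{j+4}\le\max_\Lambda|u|$, and (3) follows.

*Step 3: comparing two configurations.* Fix all states outside $\Phi$, and suppose $n=n_j>0$. Call a choice of the states in $\Phi$ *resonant* if $n_{j'}=n$. Suppose a resonant choice $\omega^0$ exists. Fix it, and fix a solution $u^0$ for $\omega^0$ that falls at $j'$ and has $\max_\Lambda|u^0|=1$. We claim that every resonant $\omega$ has a solution $u$ that falls at $j'$ and satisfies
$$\max_\Lambda|u-u^0|\le10^{-3}.\tag{4}$$

Let $\mathcal U$ be an $n$-dimensional subspace as in the definition of $n_{j'}(\omega)$. Suppose $u-u^0$ fell at $j$ for every $u\in\mathcal U$. Then the restrictions of $u^0$ and $\mathcal U$ would span an $(n+1)$-dimensional subspace of $\mathcal S_j$ whose nonzero elements all fall at $j$. This contradicts $n_j=n$. So we can choose $u\in\mathcal U$ such that $v=u-u^0$ satisfies $a_j(v)\le a_{j+1}(v)$.

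Let $\mu$ be the maximum of $|v|$ on $Y_j\cup\dots\cup Y_{j'+1}$. It is attained at a vertex $z\notin Y_j$. There are three cases.

- If $z\in Y_{j'+1}$, then (3) gives $\mu\le4^{4-\ell}(2+\mu)$.
- If $z\notin Y_{j'+1}\cup\Lambda$, then $B(z,\rho(z)-1)$ misses $\Lambda$. So $v$ is a solution there, and (1) gives $\mu=0$.
- If $z\in\Lambda$, we use $(H_\omega-E)v=(H_{\omega^0}-H_\omega)u^0$. Every edge in which the two graphs differ has both ends in $\Lambda$, and $z$ is not a hub. Hence $(|E|-2M)\mu\le2M$.

In each case $\mu\le10^{-3}$. This gives (4). In particular $u\ne0$, so $u$ falls at $j'$.

*Step 4: one face removes a resonance.* By (1), $|u^0|\le\frac14$ at the inner vertices in $\Lambda$. So there are $b\in\Phi$ and a face $f\in b$ with a corner at which $|u^0|=1$. Both depend only on the states outside $\Phi$.

Let $\omega$ and $\omega'$ differ only in that $f$ is filled in $\omega'$ and not in $\omega$. We claim that they are not both resonant. Otherwise, take solutions $u$ and $u'$ as in (4). Let $u''$ be $u'$ with its values at the inner vertices of $f$ replaced by $0$. Solving the three equations at these vertices gives
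$$(H_\omega-E)u''=-\Gamma\,u'|_f,\qquad \Gamma=2\eta I+A_3(E-4\eta+A_3)^{-1}A_3 .$$
Here $A_3$ is the adjacency matrix of a triangle, and the right side is supported on the three corners of $f$. The eigenvalues of $\Gamma$ are
$$2\eta+\frac4{E-4\eta+2}\qquad\text{and}\qquad2\eta+\frac1{E-4\eta-1}.$$
They have the same sign. Their moduli are at least $1/(2|E|)$ and differ by a factor of at most $5$. Since $1\le\|u^0|_f\|\le\sqrt3$, inequality (4) implies
$$\big|\langle u|_f,\Gamma u'|_f\rangle\big|\ge\frac1{4|E|}\ge\frac1{20(2L)^\nu}.$$

Now apply Green's formula for $H_\omega$ to $u$ and $u''$ on $\{h\le j'\ell\}$. It expresses the same inner product as a sum over the edges from $Y_{j'}$ to $Y_{j'+1}$. By (3) and (T1), this sum has modulus at most $8(2L)^{2\nu}16^{4-\ell}$. For large $\lambda$ the two bounds are incompatible, which proves the claim.

By (R), whatever the states of the other blocks, $\omega_b$ gives a non-resonant configuration with probability at least $\theta$. If no resonant choice exists, this is trivially true. Thus
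$$\mathbb P^*(n_{j+\ell}<n_j\mid n_0,\dots,n_j)\ge\theta\qquad\text{on }\{n_j>0\}.\tag{5}$$

*Step 5: conclusion.* Put $J=\ell^{\nu+3}$. Split $[0,J]$ into $\ell^{\nu+1}$ groups, each consisting of $\ell$ intervals of length $\ell$. If $n_J>0$, then $n_j$ is positive and constant on one whole group, because $n_0\le\ell^{\nu+1}$. By (5), $\mathbb P^*(n_J>0)\le\ell^{\nu+1}(1-\theta)^\ell$.

Suppose $n_J=0$. Let $u$ be a solution on $B(y,\sqrt L-1)$ with $|u|\le1$ on $B(y,\sqrt L)$. Then $a_J\le a_{J+1}$, and (2) gives $a_i\le a_{i+1}/4$ for $J<i<W/\ell$. Hence $a_J$ and $a_{J+1}$ are at most $4^{-W/(2\ell)}$.

Apply Lemma 2(a) to $\Omega=\{h\le J\ell\}$. By (T1) we have $|\bar\Omega|\le|S'|(J\ell+1)^\nu$, so we may take $N=\ell^{(\nu+3)^2}$. Since $W=N^4$,
$$|u(y)|\le2N^2e^{N^3}4^{-N^4/(2\ell)}\le\tfrac14 .$$
So $\rho(y)\le\sqrt L$. $\square$

**Proof of Proposition 2.** If $x\notin R_0$, then $B(x,2L_0)$ contains no hub by (T1). So $x$ is $0$-good for every $\omega$.

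Assume the claim for $k$. Use the notation above and put $K=3\alpha$. If $|S\setminus R_k|>K(5\ell)^\nu$, then by (T1) the set $S\setminus R_k$ contains $K$ vertices at mutual distance greater than $5\ell$. By independence this has probability at most $((2L)^\nu\ell^{-q})^K\le L^{-3q/2}$. Otherwise $|S|\le\ell^{\nu+1}$ by (T2).

By Lemma 3, the bound $|S|\le\ell^{\nu+1}$ and (G1) at level $k+1$ both hold outside an event of probability
$$L^{-3q/2}+\ell^{2\nu+2}(1-\theta)^\ell\le L^{-q}.$$
We show that they imply (G2) and (G3).

*(G2).* On the $(\sqrt L+\ell)$-neighbourhood of $S$, the function $d(x,\cdot)$ takes fewer than $L/4$ values. So a path from $x$ to distance $L/2$ contains a vertex $z\in B(x,L/4)$ with $d(z,S)>\sqrt L+\ell$. As $z$ is $k$-good, the path meets a $k$-free block with $\bar b\subseteq B(z,\ell)$. Every hub within distance $\sqrt L$ of $\bar b$ is $k$-good and so has $\rho\le\sqrt\ell$. Hence $b$ is $(k+1)$-free.

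*(G3).* Stop the chain at its first exit from $B(x,L)$, and cut it into pieces as follows.

- From a vertex of $S$, take one step. It has length at most $\sqrt L$, and this happens at most $|S|$ times.
- From a vertex $z\notin S$, follow the chain until it leaves $B(z,\ell)$. Such a piece covers distance at most $\ell+\sqrt\ell$. Unless it is the last piece, it has at least $\beta_k\ell$ steps.

The number of steps is therefore at least
$$\beta_k\ell\Big(\frac{L-|S|\sqrt L}{\ell+\sqrt\ell}-1\Big)\ge\beta_{k+1}L.\qquad\square$$

## 3. The point spectrum

We now pass from one energy to all energies, including the algebraic ones.

**Proposition 3.** *Almost surely, every polynomially bounded reduced solution $u$ at an energy $|E|\ge E_0=10^4\lambda^\nu$ satisfies $|u(x)|\le C_u2^{-d(o,x)/10}$.*

**Proof.** It suffices to treat $E\in I=\{E_0\le|E|\le E_1\}$ for a fixed $E_1>E_0$. Let $k$ be large, $\ell=L_k$ and $L=L_{k+1}$. By (T3), $B(o,L_{k+3})$ misses $R_k$.

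Suppose $x\notin R_k$ is $k$-good at a transcendental energy $E'\in I$ with $|E-E'|\le\exp(-2\ell^{3\nu})$. Lemma 2(b) with $N=\ell^\nu$ and (1) give
$$|u(y)|\le\tfrac12\max_{B(y,\rho(y))}|u|\qquad\text{for } y\in B(x,\ell),$$
where $\rho$ refers to $E'$. If $u(x)\ne0$, moving repeatedly to a maximum produces a chain along which $|u|$ at least doubles at each step. By (G3),
$$|u(x)|\le2^{-\ell/2}\max_{B(x,2\ell)}|u|.\tag{6}$$

Choose an $\exp(-3\ell^{3\nu})$-dense set $\mathcal N_k\subset I$ of at most $\exp(4\ell^{3\nu})$ transcendental numbers. Put $K=\ell^{3\nu+1}$, and consider two events.

1. For every $E'\in\mathcal N_k$, the vertices of $B(o,L)$ that are not $k$-good at $E'$ are covered by $K$ balls of radius $5\ell$.
2. For every eigenvalue of $H_{B(o,L)}$, all $x$ with $2L\le d(o,x)\le L_{k+3}$ are $k$-good at the point of $\mathcal N_k$ nearest to that eigenvalue.

By Proposition 2 and independence, the first event fails with probability at most $|\mathcal N_k|(L^\nu\ell^{-q})^K\le\exp(4\ell^{3\nu}-K)$. In the second event, the eigenvalues are independent of the blocks that determine whether $x$ is good. So it fails with probability at most $L^\nu L_{k+3}^\nu\ell^{-q}$. Both bounds are summable in $k$. Hence almost surely both events occur for all large $k$.

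Now let $u\ne0$ be as in the statement, and let $k$ be large depending on $u$. Apply the first event to the point of $\mathcal N_k$ nearest to $E$. It gives $r\in[L/2,\,3L/4]$ such that all vertices with $|d(o,\cdot)-r|\le L^{3/4}$ are $k$-good. Iterating (6), we get
$$|u|\le2^{-L^{3/4}/5}\max_{B(o,2L)}|u|$$
on the spheres of radii $r$ and $r+1$. Thus $u\mathbf 1_{B(o,r)}$ is an approximate eigenvector, and $E$ lies within $e^{-\sqrt L}$ of an eigenvalue of $H_{B(o,L)}$.

The point of $\mathcal N_k$ nearest to this eigenvalue is within $\exp(-2\ell^{3\nu})$ of $E$. By the second event, (6) holds whenever $2L\le d(o,x)\le L_{k+3}$. For $4L_{k+1}\le d(o,x)\le4L_{k+2}$ we may therefore iterate it $\lfloor d(o,x)/(4\ell)\rfloor$ times. Since $u$ is polynomially bounded, this gives $|u(x)|\le2^{-d(o,x)/10}$. These annuli cover all but finitely many vertices. $\square$

**Proof of Theorem 2.** We use the standard expansion in generalized eigenfunctions. By Lemma 1, $w(x)=(1+d(o,x))^{-\nu-2}$ is summable. Let $m_{xy}$ be the spectral measure of the pair $\delta_x,\delta_y$. Put $m=\sum_xw(x)m_{xx}$ and $g_{xy}=dm_{xy}/dm$.

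For $m$-almost every $E$, each function $x\mapsto g_{xy}(E)$ is a solution, and
$$|g_{xy}(E)|\le(w(x)w(y))^{-1/2},\qquad\sum_xw(x)g_{xx}(E)=1 .$$
So $m$-almost every $E$ has a nonzero polynomially bounded solution.

If $E$ is transcendental, this solution is reduced. If moreover $|E|\ge E_0$, it lies in $\ell^2$ by Proposition 3. Hence on $\{|E|\ge E_0\}$ the measure $m$ is carried by the algebraic numbers together with the eigenvalues. This set is countable, so the spectrum there is pure point.

Each eigenspace is the orthogonal sum of the closed span of its finitely supported elements and the space of its reduced elements. The first summand has a finitely supported orthonormal basis by Gram–Schmidt. Proposition 3 applies to the second. $\square$

## 4. The uniform infinite planar triangulation

Let $G$ be the UIPT. The number of rooted simple triangulations of the sphere with $n$ vertices is asymptotic to $c\,\gamma^{-n}n^{-5/2}$, where $\gamma=27/256$ [AS, Section 2].

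Let $t$ be a finite rooted triangulated disc, and let $t'$ be a simple triangulation obtained by inserting $N$ vertices into its faces. Replacing $t$ by $t'$ is a bijection from the triangulations with $n$ vertices containing $t$ to those with $n+N$ vertices containing $t'$. Apply this to all larger discs and let $n\to\infty$. We obtain:

**(Q)** The replacement maps $\{t\subset G\}$ onto $\{t'\subset G\}$ and multiplies the probability of every measurable subset by $\gamma^N$.

In a simple plane graph, two $3$-cycles that share two vertices share an edge. So $3$-cycles do not cross, and their interiors are nested or disjoint.

**Lemma 4.** *There is a random triangulation $T\subseteq G$ such that, given $T$, the graph $G$ is a $\theta$-random filling of $T$. Here $\theta>0$ is an absolute constant.*

**Proof.** Call a $3$-cycle an *octahedron* if its interior is a copy of a filled face and none of its inner vertices lies on the root edge. Each octahedron contains exactly seven faces, so distinct octahedra have disjoint interiors. Let $T$ be obtained from $G$ by deleting the inner vertices of all octahedra.

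The triangulation $T$ may again contain octahedra. The seven faces of each of them form a block, and every other face is a block by itself. A filling of $T$ is reduced to $T$ by the deletion exactly when each block of seven faces contains a filled face.

By (Q), given $T$ and all other states, the state of $b$ equals $s$ with probability proportional to $\gamma^{3|s|}$, where $s=\emptyset$ is excluded if $|b|=7$. This law does not depend on the other states. Hence the states are independent given $T$, and (R) holds. $\square$

To prove tameness we use the UIPT $\widehat G$ in which multiple edges, but no loops, are allowed. Collapsing the $2$-cycles of $\widehat G$ away from the root face gives its simple core. With positive probability the core is infinite, and conditioned on this event it has the law of $G$ [AS, Section 7]. So we may regard $G$ as a subgraph of $\widehat G$ and use almost sure properties of $\widehat G$.

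In the rest of this section, balls refer to $\widehat G$ unless stated otherwise. The volume $\operatorname{vol}$ of a vertex set is the sum of its degrees, and $c,C$ are absolute constants.

### Exploration

We use the peeling process [An, CL], but we leave finite holes unfilled. Start with the root edge, regarded as a map with one hole of length $2$. At each step choose a vertex on a hole at minimal distance from $o$, and an edge of that hole at this vertex. Ties are broken by a fixed rule depending only on the explored map.

Then reveal the triangle behind that edge. It either has a new vertex or splits the hole in two. A hole of length $2$ may instead turn out to be empty, and is then closed. The total length of the holes grows by at most one per step.

We need the following facts; see [AS, Sections 4–5], [An, Proposition 5.1] and [CL, Sections 2–3 and Theorem 1]. Put
$$Z_p=\frac{(2p-4)!}{(p-2)!\,p!}\Big(\frac94\Big)^{p-1},\qquad C_p=\frac{(2p-3)!}{(p-2)!^2}\Big(\frac94\Big)^p .$$

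- **(P1)** Exactly one hole has an infinite filling. Given the explored map, a hole of length $p$ is this *infinite hole* with probability proportional to $C_p/Z_p$, that is, to $p(p-1)(2p-3)$. Given also which hole is infinite, the fillings are independent. The infinite one is the UIPT of the $p$-gon. A finite one is a Boltzmann triangulation, with on average $(p-1)(2p-3)/3$ inner vertices.
- **(P2)** Observed at the steps made in it, the length of the infinite hole is a Markov chain on $\{2,3,\dots\}$. It is the Doob transform, by $9^{-p}C_p\asymp\sqrt p$, of a centred random walk. The steps $\xi$ of this walk have the law $\mathbb P(\xi=1)=2/3$, $\mathbb P(\xi=-i)=2\cdot9^{-i}Z_{i+1}\asymp i^{-5/2}$. After $n$ steps, the chain divided by $n^{2/3}$ converges in law to a positive random variable.

Let $\tau_r$ be the first time at which no vertex of $B(o,r)$ lies on a hole. The triangles revealed by then are exactly those touching $B(o,r)$, and there are at most as many closures as triangles. So
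$$\tfrac13\operatorname{vol}B(o,r)\le\tau_r\le2\operatorname{vol}B(o,r).$$

**Lemma 5.** $\mathbb P(\operatorname{vol}B(o,r)>r^{14})\le Ce^{-cr}$.

**Proof.** Let $r$ be large, and put $P=r^3$, $t=100(r+1)P$ and $n=r^{13}$. It suffices to bound $\mathbb P(\tau_r>n)$.

*The infinite hole.* While the chosen vertices have distance $j$ from $o$, all new vertices have distance $j+1$. So as long as the infinite hole has length at most $P$, at most $(r+1)P$ chosen vertices can leave it before time $\tau_r$.

A step in the infinite hole at length $p\ge3$ removes the chosen vertex from it with probability at least $Z_2C_{p-1}/C_p\ge1/12$. Length $2$ is always followed by length $3$. Hence, outside an event of probability $Ce^{-cr}$, at most $t$ steps are made in the infinite hole before either $\tau_r$ occurs or its length reaches $P$.

By (P2), $\mathbb Ee^{s\xi}\le\exp(Cs^{3/2})$ for $0\le s\le1$. By Doob's inequality, the length reaches $P$ within $t$ steps with probability at most $C\sqrt P\exp(-sP+Cts^{3/2})$. For $s$ a small multiple of $r^{-2}$, this is at most $Ce^{-cr}$.

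So outside an event of probability $Ce^{-cr}$, up to time $\tau_r$ the infinite hole has length less than $P$ and receives at most $t$ steps.

*Long holes.* Let $\sigma$ be the first time at which some hole has length $P$. On $\{\sigma\le\min(\tau_r,n)\}$ the total length of the holes at time $\sigma$ is at most $n+2$. By (P1), the hole of length $P$ is then the infinite one with conditional probability at least $cn^{-3}$. Therefore
$$\mathbb P(\sigma\le\min(\tau_r,n))\le Cn^3e^{-cr}.$$

*Finite holes.* A $p$-gon with $i$ inner vertices is completely explored in $3i+2p-3$ steps. By (P1), a finite hole of length $p$ needs on average $v(p)=p(2p-3)$ steps.

Let $\mathcal M$ be the number of steps made so far in finite holes, plus the sum of $v$ over the current finite holes, minus the sum of $v$ over all holes split off from the infinite hole, taken at their creation. For the filtration that also records which hole is infinite, $\mathcal M$ is a martingale starting at $0$. Before $\sigma$ its increments are at most $CP^2$ in modulus.

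Suppose $\tau_r>n$, $\sigma>n$, and at most $t$ of the first $n$ steps are made in the infinite hole. Then $\mathcal M_n\ge n-t-2tP^2\ge n/2$. By Azuma's inequality this has probability at most $\exp(-cn/P^4)=e^{-cr}$. $\square$

As a local limit of maps rooted at a uniform oriented edge, $\widehat G$ satisfies the mass transport principle. Say that an oriented edge *sees* an event $\mathcal B$ if the map rerooted at that edge lies in $\mathcal B$. Mass transport and Lemma 5, used for all radii at least $R$, give
$$\mathbb P(\text{some edge starting in }B(o,R)\text{ sees }\mathcal B)\le\mathbb E[\operatorname{vol}B(o,R);\mathcal B]\le R^{14}\,\mathbb P(\mathcal B)+Ce^{-cR}.\tag{7}$$

The next lemma replaces independence. Let $\zeta\le n$ be a stopping time of the exploration, and let $\mathcal B$ be determined by the exploration up to $\zeta$. The *region* of an oriented edge is the vertex set explored from it up to $\zeta$. Let $Q_K(R)$ be the probability that there are $K$ oriented edges starting in $B(o,R)$ that see $\mathcal B$ and have disjoint regions. Put $Q_0=1$.

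**Lemma 6.** *If $n$ is large and $R\ge n^3$, then*
$$Q_K(R)\le2R^{14}\,\mathbb P(\mathcal B)\,Q_{K-1}(3R)+Ce^{-cR}.$$

**Proof.** Given $K$ such edges, choose the one whose region, together with its finite holes, has the fewest vertices. Regions are connected, so each of the other regions lies inside a single hole of this one. By minimality they all lie in its infinite hole.

For an infinite triangulation $U$ of a polygon, let $\mathcal A$ be the following event: there are $K-1$ oriented edges, starting within distance $2R$ of $\partial U$, whose explorations up to $\zeta$ avoid $\partial U$, have disjoint regions, and realize $\mathcal B$. This event does not depend on what is glued to the other side of $\partial U$.

The chosen edge sees the event that $\mathcal B$ holds and that the filling of the infinite hole at time $\zeta$ lies in $\mathcal A$. Let $\mathbb P_p$ be the law of the UIPT of the $p$-gon. By (7) and (P1),
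$$Q_K(R)\le R^{14}\,\mathbb P(\mathcal B)\max_{p\le n+2}\mathbb P_p(\mathcal A)+Ce^{-cR}.$$

To bound $\mathbb P_p(\mathcal A)$, peel $\widehat G$ in its infinite hole only, until that hole has length exactly $p$. The length starts at $2$ and grows by at most one per step. By (P2), with probability at least $1/2$ this takes fewer than $R$ steps, and then the boundary of the hole lies in $B(o,R)$.

The filling of the hole is independent of this event and has law $\mathbb P_p$. If it lies in $\mathcal A$, the event defining $Q_{K-1}(3R)$ occurs. Thus $\mathbb P_p(\mathcal A)\le2Q_{K-1}(3R)$. $\square$

**Proof of Theorem 3.** Take $T$ from Lemma 4, and let $\nu=16$. Define $\widehat R_k$ recursively as the set of vertices $x$ of $\widehat G$ for which one of the following holds.

(a) $\operatorname{vol}B(y,r)>r^{14}$ for some $y,r$ with $r\ge L_{k-1}$ and $d(x,y)+r\le3L_k$.

(b) $k\ge1$ and $\operatorname{vol}\big(\widehat R_{k-1}\cap B(x,2L_k)\big)>L_{k-1}^{15}$.

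The event $\{o\in\widehat R_k\}$ is determined at time $\zeta=\min(\tau_{3L_k},L_k^{15})$. Indeed, if $\tau_{3L_k}>L_k^{15}$, then (a) holds with $y=o$. Otherwise all edges at $B(o,3L_k)$ are known. The region lies in $B(o,3L_k+1)$.

We show by induction that $\mathbb P(o\in\widehat R_k)\le L_k^{-q}$ if $\lambda$ is large. By Lemma 5 and (7), condition (a) holds at $o$ with probability at most $CL_k^{15}e^{-cL_{k-1}}\le\frac12L_k^{-q}$. This settles $k=0$.

Suppose that at level $k+1$ condition (b) holds at $o$ and (a) fails. Put $K=3\alpha$. Since $L_k^{15}\ge K(7L_k)^{14}$, the set $\widehat R_k\cap B(o,2L_{k+1})$ contains $K$ vertices at mutual distance greater than $7L_k$. Edges starting at these vertices have disjoint regions.

Apply Lemma 6 $K$ times, with $\mathcal B=\{o\in\widehat R_k\}$ and starting from $R=2L_{k+1}$. Each factor $2(3^iR)^{14}\mathbb P(\mathcal B)$ with $i<K$ is at most $L_k^{-q/2}$. So the probability in question is at most
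$$L_k^{-qK/2}+KCe^{-cL_{k+1}}\le\tfrac12L_{k+1}^{-q}.$$
This completes the induction. By (7) and the Borel–Cantelli lemma, almost surely $\widehat R_k$ misses $B(o,L_{k+3})$ for all large $k$.

Let $X$ be the complete filling of $T$. Define $\pi:X\to\widehat G$ by fixing the vertices of $T$ and sending the three inner vertices of each face to one corner of that face. The map $\pi$ does not increase distances, and $|\pi^{-1}(V)|\le4\operatorname{vol}V$ for every vertex set $V$. Hence the sets $R_k=\pi^{-1}(\widehat R_k)$ satisfy (T1)–(T3) in $X$ with $\nu=16$. $\square$

## 5. A class of examples and the spectrum as a set

**Lemma 7.** *Almost surely, every finite simple triangulation of a triangle occurs as the interior of a $3$-cycle of $G$.*

**Proof.** Fix such a triangulation with $N\ge1$ inner vertices, and let $\mathcal A$ be the event that it does not occur. Enumerate the faces of $G$ by a fixed rule. Let $\mathcal A_j$ be the image of $\mathcal A$ under inserting the triangulation into the $j$-th face.

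Distinct occurrences have disjoint interiors, so each element of $\mathcal A_j$ has exactly one occurrence. Hence the events $\mathcal A_j$ are disjoint. By (Q), each has probability $\gamma^N\mathbb P(\mathcal A)$. So $\mathbb P(\mathcal A)=0$. $\square$

**Proof of Theorem 1.** Part (ii) follows from Theorems 2 and 3, with a fixed large $\lambda$. Essential self-adjointness follows from Lemma 1.

To determine the spectra it suffices, by Lemma 7, to construct approximate eigenfunctions in finite triangulations. Large patches of the triangular lattice give $[0,9]\subseteq\sigma(\Delta)$ and $[-3,6]\subseteq\sigma(A)$.

For the remaining energies, join two poles $p_+,p_-$ to all vertices of a long cycle $(v_j)$. Fix $m\ge1$. Insert a vertex $w_{j,1}$ into the face $p_+v_jv_{j+1}$. Then, for $1\le i<m$, insert $w_{j,i+1}$ into the face $w_{j,i}v_jv_{j+1}$. Consider the functions
$$u(p_\pm)=0,\qquad u(v_j)=e^{\mathrm ij\phi}x,\qquad u(w_{j,i})=e^{\mathrm ij\phi}y_i .$$
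Away from the poles, $\Delta$ and $A$ act on them as Hermitian matrices $\Delta(\phi)$ and $A(\phi)$ of size $m+1$, which depend continuously on $\phi$.

Let $\phi\in2\pi(\mathbb Q\setminus\mathbb Z)$, and restrict an eigenvector to a large number of full periods. The sums over the neighbours of the poles vanish. So the error in the eigenvalue equation stays bounded, while the norm tends to infinity. Choose a face away from the support as the outer face and apply Lemma 7. Since spectra are closed, for every $\phi$ all eigenvalues of $\Delta(\phi)$ lie in $\sigma(\Delta)$, and all eigenvalues of $A(\phi)$ lie in $\sigma(A)$.

In $A(\phi)$, the coupling between $x$ and $(y_i)$ has norm $\sqrt m\,|1+e^{\mathrm i\phi}|$, and the two diagonal blocks have norm at most $2$. As $\phi$ runs from $0$ to $\pi$, the extreme eigenvalues therefore sweep out $\pm[2,2\sqrt m-2]$. Letting $m\to\infty$ gives $\sigma(A)=\mathbb R$.

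The matrix $\Delta(\pi)$ has the eigenvalue $2m+6$, with eigenvector $x=1$, $y=0$. The quadratic form of $\Delta(0)$ is
$$2|x|^2+|y_1|^2+\sum_{i<m}|y_i-y_{i+1}|^2+2\sum_{i\le m}|x-y_i|^2 .$$
This is at most twice the Laplacian form of the complete graph on $m+2$ vertices, evaluated at $(0,x,y_1,\dots,y_m)$. Hence $\Delta(0)\le2m+4$. The top eigenvalue thus sweeps out $[2m+4,2m+6]$ for every $m\ge1$. Together with $[0,9]$ and $\Delta\ge0$, this gives $\sigma(\Delta)=[0,\infty)$. $\square$

**Remark.** Take the cycle $(v_j)$ of even length. Between it and $p_-$ place a second cycle $(z_j)$, where $z_j$ is adjacent to $v_j$, $v_{j+1}$ and $p_-$. The function equal to $(-1)^j$ at $v_j$ and to $0$ elsewhere is an eigenfunction of $\Delta$ with eigenvalue $2m+7$. It vanishes on the faces at $p_-$. By Lemma 7, the UIPT therefore has finitely supported eigenfunctions at arbitrarily high energy. This is why Lemma 2 is restricted to transcendental energies and reduced solutions.
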